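# Edit Distance in Time $n\cdot 2^{(\log n)^{1-\Omega(1)}}$: a $1+o(1)$ Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We approximate the edit distance of two strings of length $n$ within a factor $1+(\log n)^{-c}$ in randomized time $O(n\cdot 2^{(\log n)^{1-c}})$, for an absolute constant $c>0$. Andoni and Nosatzki obtained a factor depending on $\epsilon$ in time $n^{1+\epsilon}$. A recent preprint of OpenAI obtains any fixed factor $1+\epsilon$ in time $n^{1+o(1)}$, with an overhead bound exceeding $n^{1/\log\log n}$.

An overhead of $n^{\Omega(1/\log\log n)}$ is unavoidable for algorithms that sample positions of one string and try every shift for each. We pass this barrier with a recursive search in which different shifts sample different positions. The search loses only a $1+o(1)$ factor of work per scale.

## 1 Introduction

The edit distance $\mathrm{ed}(x,y)$ is the least number of single-symbol insertions, deletions and substitutions that turn $x$ into $y$. Dynamic programming computes it in quadratic time, and a polynomially faster exact algorithm would refute the Strong Exponential Time Hypothesis [BI15].

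Approximation can be much faster. Andoni and Onak [AO12] achieved a factor $2^{\tilde O(\sqrt{\log n})}$ in almost-linear time. Andoni, Krauthgamer and Onak [AKO10] achieved $(\log n)^{O(1/\epsilon)}$ in time $n^{1+\epsilon}$. A constant factor in strongly subquadratic time first appeared in [CDG+18]. After work on far pairs of strings [KS20, BR20], Andoni and Nosatzki [AN20] obtained a factor $f(1/\epsilon)$ in time $n^{1+\epsilon}$, with $f$ doubly exponential.

In 2026, Mao and Rubinstein [MR26] obtained a factor $1+\epsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$. OpenAI [Ope26] then obtained it in expected time $n^{1+o(1)}$, for every fixed $\epsilon$. This $o(1)$ decays slowly: the parameters of that proof give an exponent above $1+1/\log\log n$.

There is a natural barrier at that exponent. A constant-factor approximation must read $n^{\Omega(1/\log\log n)}$ symbols of $x$ even if it knows all of $y$ [AKO10]. So it cannot be faster than $n^{1+\Omega(1/\log\log n)}$ if it compares each symbol it reads against all of $y$.

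**Our main result** lowers the exponent to $1+(\log n)^{-c}$, and lowers the error at the same time.

**Theorem 1.1.** *Let $c=1/1500$. There is a randomized algorithm that, given strings $x,y$ of length at most $n$, runs in time $O(n\cdot 2^{(\log n)^{1-c}})$ and with probability at least $1-1/n$ outputs $\hat d$ satisfying*
$$\mathrm{ed}(x,y)\le \hat d\le \big(1+(\log n)^{-c}\big)\,\mathrm{ed}(x,y).$$

In the same running time, the trade-off of [AKO10] gives a factor $2^{\tilde O((\log n)^c)}$. The error in Theorem 1.1 is small enough that we can also recover the edits.

**Corollary 1.2.** *With $c/5$ in place of $c$, the algorithm can also output a sequence of edits meeting the same bounds.*

We have not optimized $c$, and the bounds are purely asymptotic. We do not reach time $n\,\mathrm{polylog}\,n$, which remains open even for a constant factor.

Section 2 fixes notation and Section 3 gives an overview. Section 4 proves Theorem 1.1 from three guarantees, which are established in Sections 5–9. Section 10 proves the corollary.

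### 1.1 Related work

Our outer framework is adapted from [Ope26]. We take from it:

- interval states joined at a cost, and a rounded comparison tree;
- averaged preliminary tables, and the prediction of shifts from prefix costs;
- a telescoping variance bound, related to the multiscale deviation of [MR26];
- online learning across a sequence of tables, and the way recursive calls are counted.

We prove the versions we need and use no theorem of [Ope26] as a black box. The new parts are the strip search of Sections 5–7 and its coupling to the learner in Lemma 4.4. The search has a dense/sparse dichotomy in the spirit of [CDG+18], but does not route comparisons through centers.

Other recent work treats factor exactly 3 [Gor26], metric edit costs [MTW26, DKK26], and sublinear time [BCFN22].

## 2 Preliminaries: Setup and Notations

We use a word RAM, with symbols given as $O(\log n)$-bit integers. Logarithms are binary. We assume $n$ exceeds an absolute constant, since otherwise we can compute exactly. Set
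$$h=\lceil\log n\rceil,\quad \Lambda=\lceil h^{1/1400}\rceil,\quad L=\Lambda^2,\quad M=2^L,\quad A=4^\Lambda,\quad H=\lceil h/L\rceil,\quad T=\lceil H/L\rceil,$$
$$\delta=h^{-2},\qquad \gamma=L^{-10},\qquad \beta=\gamma^{30},\qquad \lambda=L^3 .$$
Every fixed power of $h$ is below $A$, and every fixed power of $A$ is below $M$. Also $L^{640}\le T\le H\le h$.

### 2.1 Intervals and tables

Write $x(l,l']=x_{l+1}\cdots x_{l'}$. Append a common suffix to both strings so that $|x|=M^H\le 2nM$. A *block* of *level* $k$ is an interval $(jM^k,(j+1)M^k]$ of $x$.

A *state* $v=(I,Q)$ is a block together with a possibly empty interval of $y$. Let $\mathrm{ed}(v)$ be the distance between the two substrings. Let $z(v)=|Q|-|I|$, so that $|z(v)|\le\mathrm{ed}(v)$. There are fewer than $n^4$ states.

A state is *terminal* if its level is 0 or $\mathrm{ed}(v)=0$. At level 0, a binary search among the occurrences of one symbol in $y$ computes $\mathrm{ed}(v)$.

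A *table* $F$ assigns to each state a rational with $h^{O(1)}$ bits, and equals $\mathrm{ed}$ on terminal states. It is *sound* if $F\ge\mathrm{ed}$, and *$a$-approximate* if also $F\le a\cdot\mathrm{ed}$. Our first table comes from the following result, applied to logarithmically many thresholds.

**Theorem 2.1** ([AKO10, Theorem 3.1]). *Let $b\ge2$ be an integer and $N$ a power of $b$. The edit distance of two strings of length $N$ can be approximated within a factor $O(b\log_bN)$, with probability $2/3$, in time $N(\log N)^{O(\log_bN)}$.*

Consider a state of level $k\ge1$. If $|Q|>2|I|$, then $|Q|$ is a 2-approximation. Otherwise test equality, and then pad both substrings with a new symbol to length $2^\Lambda M^k$. Padding multiplies the distance by a factor in $[1,2]$. Apply Theorem 2.1 with $b=2^\Lambda$, take the median of $O(h)$ runs, and rescale.

This defines an integer table $U_0$, the *seed*, which is $A$-approximate except with probability $n^{-2}$. An entry of level $k$ takes time $M^k2^{O(h\log h/\Lambda)}$. From now on we assume the seed is correct. In particular, it identifies the states of distance 0.

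### 2.2 The graph of a state

Let $v=((l_0,l_M],(p,p'])$ be non-terminal, with child blocks $I_i=(l_{i-1},l_i]$. Its graph has *cuts* $0,\dots,M$, each a copy of the real line. Position $r$ of $y$ is the point $s=(r-p)-(l_i-l_0)$ of cut $i$. The *source* is point 0 of cut 0, and the *sink* is point $z(v)$ of cut $M$.

A state $e=(I_i,(r,r'])$ leads from position $r$ on cut $i-1$ to position $r'$ on cut $i$, and so changes $s$ by $z(e)$. It is an *edge* of *row* $i$ if:

1. both its ends satisfy $|s|\le2U_0(v)$;
2. $U_0(e)\le2A\,U_0(v)$;
3. $r$ and $r'$ are divisible by an integer power of two that is at least $\frac{\delta}{4A}\max\{U_0(e),U_0(v)/M\}$.

A *path* $\pi=(e_1,\dots,e_M)$ uses one edge of each row. It goes from source to sink, moving along the cuts to join these edges. Let $\mathrm{mv}(\pi)$ be the total length of the moves. For a table $F$, put
$$F(\pi)=\mathrm{mv}(\pi)+\sum_iF(e_i),\qquad \mathrm{dist}_F(v)=\min_\pi F(\pi).$$

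**Lemma 2.2.**

*(a) Every path has $\mathrm{ed}(\pi)\ge\mathrm{ed}(v)$.*

*(b) Some path $\pi_v$ has $\mathrm{ed}(\pi_v)\le(1+8\delta)\,\mathrm{ed}(v)$.*

*(c) All edges lie in a set of at most $M^4$ states computable from $v$ and $U_0(v)$. Every edge has $U_0(e)\le M\,\mathrm{ed}(v)$.*

*(d) Fix a row and an interval of length $\rho>0$ on each of its two cuts. At most $(5A/\delta)^2$ edges with $U_0(e)\ge\rho$ join these intervals.*

*Proof.* (a) Define
$$f_i(r)=\mathrm{ed}\big(x(l_0,l_i],\,y(p,\max(p,r)]\big)+\max(0,p-r).$$
This is 1-Lipschitz in $r$, with $f_0(p)=0$ and $f_M(p')=\mathrm{ed}(v)$. An edge $e=(I_i,(r,r'])$ satisfies $f_i(r')\le f_{i-1}(r)+\mathrm{ed}(e)$. To see this, concatenate the alignments. If $r<p$, also delete $y(r,\min(p,r')]$, which the decrease in the second term pays for. Summing along $\pi$ gives (a).

(b) Let $k=\mathrm{ed}(v)$. Split an optimal alignment into $M$ states with distances $k_i$ summing to $k$. Their ends have $|s|\le k$. Put $t_i=\delta(k_i+k/M)$, and round both ends of the $i$-th state down to multiples of the largest power of two not exceeding $\max(1,t_i)$.

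Each end moves by at most $t_i$, and $\sum t_i=2\delta k$. So the distances increase by at most $4\delta k$ in total, and the moves cost at most $4\delta k$. Conditions 1 and 2 hold. The $i$-th rounded state has $U_0\le2A(k_i+k/M)$, and its power of two exceeds $t_i/2$. This gives condition 3.

(c), (d) By conditions 1 and 3, each end of an edge in a given row has at most $17AM/\delta$ possible positions. In (d), it has at most $5A/\delta$. Condition 2 gives $U_0(e)\le2A^2\mathrm{ed}(v)$. ∎

The *comparison tree* of a state $v_0$ has root $v_0$, and the children of a non-terminal node $v$ are the edges of $\pi_v$. It is used only in the analysis. Put $k_0=\mathrm{ed}(v_0)$. By (b) and induction, the distances of the nodes at any one depth sum to at most $2k_0$, and
$$\sum_{v\text{ terminal}}\mathrm{ed}(v)+\sum_{v\text{ non-terminal}}\mathrm{mv}(\pi_v)\le(1+8\delta)^Hk_0\le(1+16/h)\,k_0.\tag{1}$$

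### 2.3 Deviation of a path

Fix a sound table $V\le U_0$, called the *guide*. For non-terminal $v$, put $B=\mathrm{dist}_V(v)\ge1$ and $\sigma=z(v)/B\in[-1,1]$. The *deviation* of a path is
$$\mathrm{dev}(\pi)=V(\pi)-B+2\,\mathrm{mv}(\pi)+\sum_i|z(e_i)-\sigma V(e_i)|.$$
It is small when $\pi$ is nearly shortest under $V$ and its shift changes in proportion to its $V$-cost.

For a distribution $\mu$ on paths, $F(\mu)$ and $\mathrm{dev}(\mu)$ denote expectations, and $\mu_e$ is the probability of using $e$. Let
$$\mathcal K(v)=\{\mu:\mathrm{dev}(\mu)\le\gamma\beta B\}.$$
Every $\mu\in\mathcal K(v)$ has $V(\mu)\le2B$. We identify a path with the distribution concentrated on it.

## 3 Technical Overview

### 3.1 Prior work and main obstacles

Estimating one state is a shortest-path problem in which reading an edge is a recursive call. To run in almost-linear time, we can read only about $M$ edges.

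The algorithm of [Ope26] maintains a sequence of improving tables. An entry may read all edges from *earlier* tables, which is affordable if there are far fewer tables than levels. By itself, this propagates accuracy only one level per table. To go faster, that algorithm confines the optimal path to a predicted band and runs an online learner inside the band.

The obstacle is the width of the band. The variance bound predicts a path only up to an inverse-polylogarithmic fraction of the state's cost. For superpolylogarithmic $M$, this is far more than the cost of a typical row. For polylogarithmic $M$, the tree has $\Omega(\log n/\log\log n)$ levels, and even a constant-factor loss per level costs $n^{\Omega(1/\log\log n)}$.

### 3.2 Our high-level approach

We take $M=2^{(\log n)^{\Omega(1)}}$ and search inside the band. The search reads about $M$ edges, and it approximately competes with every path of small deviation.

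**Strip search.** In suitable coordinates, such a path is nearly horizontal. We divide a window around it into thin strips and scan all of them in *one* random piece of the rows. We then test the best strips, and some random strips, in several other pieces. These tests add only a $1+O(\gamma)$ factor to the work. If good strips are common, the random strips find them. If they are rare, the scan shortlists the right one.

A single scan fails with constant probability, and repeating it at every scale would be too expensive. So we maintain a weaker guarantee. Normalize savings over the guide to lie in $[0,1]$. If the path saves $Z$, then the search reports more than $\alpha$ with probability at least about $Z-\alpha$, for every $\alpha\ge0$. This bound is linear in $Z$, so choosing a random piece preserves it. Repetition is needed only in the cheap tests.

**Removing the search error.** The search has inverse-polylogarithmic error, which is still too much to pay at every level. We therefore limit how fast an entry may decrease from one table to the next. Tables that change slowly let a learner predict with small total regret. The limit hurts only in the few rounds in which it is active, and in those rounds the search bounds the loss.

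## 4 Top Level Algorithm

The algorithm applies the following procedure $\Lambda+1$ times, starting from $U_0$, and returns the final entry for the pair $(x,y)$. The formulas define entries at non-terminal states. An entry is computed only when first requested, using its own random bits, and is then stored.

**Refine$(U)$.**

1. Set $V_0=U$ and $V_{j+1}(v)=\min\{V_j(v),\mathrm{dist}_{V_j}(v)\}$ for $j<T$. The guide is $V=\frac1T\sum_{j<T}V_j$.
2. Set $P_0=V$. For $t=1,\dots,T$, set
$$P_t(v)=\max\Big\{(1-\lambda^{-2})P_{t-1}(v),\ \min\{P_{t-1}(v),\ \mathrm{dist}_{P_{t-1}}(v),\ X_t(v),\ E_t(v)\}\Big\}.\tag{2}$$
3. Return $\lfloor P_T\rfloor$.

The estimates $X_t(v)$ and $E_t(v)$ are defined next. They read $P_t$ only at edges of $v$, which are one level lower.

### 4.1 Main guarantees

**Theorem 4.1** (strip search; Sections 5–7). *Let $v$ be non-terminal, and suppose $\mathrm{ed}\le F\le V\le U_0$ on its edges. Given $U_0$ and $V$ there, one can compute, with $MA^3$ queries to $F$ and $M^{O(1)}$ time, a number $X$ that with probability $1-n^{-10}$ satisfies*
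$$\mathrm{dist}_F(v)\le X\le\min_\pi\big(F(\pi)+\mathrm{dev}(\pi)/\beta\big)+40\gamma LB.$$

We let $X_t(v)$ be this number for $F=P_t$, rounded up to a multiple of $\delta$.

**Theorem 4.2** (path prediction; Section 8). *Suppose $\mathcal K(v)\ne\emptyset$, $P_0=V$, and $(1-\lambda^{-2})P_{t-1}\le P_t\le P_{t-1}$ for all $t$. One can compute $\mu_t\in\mathcal K(v)$ from $P_0,\dots,P_{t-1}$ in time $M^{O(1)}$ so that every path $\pi\in\mathcal K(v)$ satisfies*
$$\sum_{t=1}^TP_t(\mu_t)\le\sum_{t=1}^TP_t(\pi)+O(B/L^2).$$

If $\mathcal K(v)$ is empty, we put $E_t(v)=\infty$. Otherwise we estimate $P_t(\mu_t)$. The moves are known, and the edges contribute $\sum_e(\mu_t)_eV(e)\cdot P_t(e)/V(e)$, where edges with $V(e)=0$ are omitted. The ratios lie in $[0,1]$, and their weights sum to at most $2B$.

Sample $\delta^{-3}$ edges in proportion to these weights. Add $\delta B$ to the resulting estimate and round up to a multiple of $\delta$. By Hoeffding's inequality, this gives $E_t(v)$ with
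$$P_t(\mu_t)\le E_t(v)\le P_t(\mu_t)+3\delta B\tag{3}$$
except with probability $n^{-10}$.

**Theorem 4.3** (total deviation; Section 9). *If $U\le U_0$ is $a$-approximate, then so is $V$, and every non-terminal $v$ satisfies*
$$V(v)\le\mathrm{dist}_V(v)+a\,\mathrm{ed}(v)/T.\tag{4}$$
*Over the non-terminal nodes of any comparison tree, $\sum_v\mathrm{dev}(\pi_v)=O(aHk_0/\sqrt T)$.*

### 4.2 Proof of Theorem 1.1

Order the entries by table and then by level. The random bits of an entry are independent of all preceding entries. If the preceding estimates succeeded, then the preceding entries are sound, by Lemma 2.2(a) and (2). So the hypotheses above hold at the current entry.

There are at most $n^5$ entries. Hence, with probability at least $1-1/n$, the seed and all estimates succeed. We assume this event, and stop the algorithm if it exceeds its time bound.

Suppose Refine receives an $a$-approximate table. Define $\mathrm{reg}(v)=\sum_{t=1}^T\big(P_t(v)-P_t(\pi_v)\big)$.

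**Lemma 4.4.** *Every non-terminal $v$ has $\mathrm{reg}(v)\le O\big(a\,\mathrm{ed}(v)/L^2+L^{316}\,\mathrm{dev}(\pi_v)\big)$.*

*Proof.* Call round $t$ *limited* if the first term of the maximum in (2) is the larger one. Note that $B\le V(\pi_v)\le2a\,\mathrm{ed}(v)$.

*Case 1: $\pi_v\in\mathcal K(v)$.* Let $r_t=\min_{\mu\in\mathcal K(v)}P_t(\mu)$, and let
$$\eta=42\gamma LB+a\,\mathrm{ed}(v)/T=O\big(a\,\mathrm{ed}(v)/L^9\big).$$
We claim that $P_t(v)\le r_t+\eta$ for all $t$. For $t=0$, this follows from (4) and $r_0\ge B$. In a limited round, it follows by induction, because $r_t\ge(1-\lambda^{-2})r_{t-1}$. In any other round, $P_t(v)\le X_t(v)$. Averaging the bound of Theorem 4.1 over a distribution attaining $r_t$ gives $X_t(v)\le r_t+\eta$.

So in limited rounds, $P_t(v)\le P_t(\mu_t)+\eta$. In the other rounds, (3) gives $P_t(v)\le P_t(\mu_t)+3\delta B$. Since $P_T(v)\ge\mathrm{ed}(v)\ge P_0(v)/A$, at most $\lambda^2\ln A\le L^7$ rounds are limited. Theorem 4.2 now gives
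$$\mathrm{reg}(v)\le O(B/L^2)+L^7\eta+3\delta TB=O\big(a\,\mathrm{ed}(v)/L^2\big).$$

*Case 2: $\mathrm{dev}(\pi_v)>\gamma\beta B$.* In a round that is not limited, $P_t(v)\le P_{t-1}(\pi_v)$. By telescoping, these rounds contribute at most $V(\pi_v)$.

In a limited round, $P_t(v)\le\lambda^2(P_{t-1}(v)-P_t(v))$. So these rounds contribute at most $\lambda^2V(v)$, which by (4) is at most $\lambda^2(V(\pi_v)+a\,\mathrm{ed}(v)/T)$.

Finally, $V(\pi_v)\le B+\mathrm{dev}(\pi_v)\le2\,\mathrm{dev}(\pi_v)/(\gamma\beta)$, and $\lambda^2/(\gamma\beta)=L^{316}$. ∎

**Approximation.** Sum the lemma over the non-terminal nodes of the comparison tree of any state $v_0$. We have $\sum_v\mathrm{ed}(v)\le2Hk_0$ and $\sqrt T\ge L^{320}$. So Theorem 4.3 gives $\sum_v\mathrm{reg}(v)\le O(aHk_0/L^2)$. This sum telescopes along the tree, and (1) yields
$$T\,P_T(v_0)\le\sum_{t=1}^TP_t(v_0)\le T(1+16/h)k_0+O(aHk_0/L^2).$$
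Since $H/T\le L$, Refine returns a $(1+O(a/L))$-approximate table. Rounding down preserves soundness because distances are integers. Starting from $a=4^\Lambda$, the factor is at most 3 after $\Lambda$ applications. After one more, it is $1+O(1/L)\le1+(\log n)^{-c}$.

**Running time.** Entries of $P_t$ are multiples of $\delta/(T\lambda^{2t})$, so they have $h^{O(1)}$ bits. Rational probabilities are sampled with the negligible error $2^{-M}$.

Number all tables $0,\dots,N$ in order of definition, so that $N=O(\Lambda T)$. Apart from the seed, an entry of level $k\ge1$ requires:

- at most $N(M^4+1)\le M^5$ entries of earlier tables, at levels at most $k$;
- at most $2MA^3$ entries of its own table, at level $k-1$;
- $M^{O(1)}$ further time, including access to stored entries.

Choose $\Gamma=2^{O(h\log h/\Lambda)}$ to bound both the seed's time per symbol and four times the last item. By induction, an entry of table $j$ and level $k$ takes time at most $\Gamma M^{6j}(4MA^3)^k$. Indeed, the three items contribute at most $1/M$, $1/2$ and $1/4$ of this bound.

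Both $M^{6N}$ and $(4A^3)^H$ are $2^{O(\Lambda H)}=2^{O(h/\Lambda)}$. The total time is therefore $n\cdot2^{O(h\log h/\Lambda)}=O(n\cdot2^{(\log n)^{1-c}})$. ∎

## 5 Strip Search Algorithm

Fix $v,V,F$ as in Theorem 4.1. If $|\sigma|>1-\gamma$, return $B$. This is valid because every path satisfies $\mathrm{dist}_F(v)\le B\le|z(v)|+\gamma B\le F(\pi)+\gamma B$. From now on, assume $|\sigma|\le1-\gamma$.

### 5.1 Heights and spans

Let $W_i(s)$ be the least $V$-cost of reaching point $s$ of cut $i$ from the source. For a point $u$, we also write $W(u)$. The function $W_i$ is 1-Lipschitz. Since $V(e)\ge|z(e)|$, we have $W_i\ge W_{i-1}$ pointwise.

The *height* of point $s$ of cut $i$ is $s-\sigma W_i(s)$. The source and sink have height 0. Two points of one cut at distance $\Delta$ have heights differing by between $\gamma\Delta$ and $2\Delta$. So each cut has exactly one point of each height $\xi$. Let $w_i(\xi)$ be the value of $W_i$ at that point.

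We have $w_i(\xi)\ge w_{i-1}(\xi)$. Indeed, if their difference is $\Delta$, then the two points have $s$-coordinates differing by $\sigma\Delta$. Thus $\Delta\ge-|\sigma||\Delta|$, which forces $\Delta\ge0$.

For an interval of rows $J=(i,i']$, define its *span* $\tau(J,\xi)=w_{i'}(\xi)-w_i(\xi)$. Let $R(J,\xi)$ and $D(J,\xi)$ be the least $V$-cost and the least $F$-cost of travelling between the points of height $\xi$ on cuts $i$ and $i'$. The *saving* is $S=R-D\ge0$.

The algorithm can compute $\tau$ and $R$ without queries. The span is additive in $J$, and $D$ is subadditive. Moreover,
$$0\le\tau\le R,\qquad\text{and }\tau,R,D\text{ are }(2/\gamma)\text{-Lipschitz in }\xi.\tag{5}$$
For $J=(0,M]$ and $\xi=0$, we have $\tau=R=B$ and $D=\mathrm{dist}_F(v)$.

### 5.2 The procedure Scan

Put $m=\gamma^{-13}$, $\omega=\gamma^{16}$ and $\theta_0=\gamma B/M$. A call has arguments $(J,\xi,\theta)$ with $\tau(J,\xi)\le\theta$. Its *window* is the interval of heights $[\xi-\omega\theta,\xi+\omega\theta]$. It estimates $S(J,\xi)$ from below. Every answer is clamped to $[0,\theta]$.

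**Scan$(J,\xi,\theta)$.**

1. If $\theta\le\theta_0$, return 0.
2. If $J$ is one row, query each of its edges that has $V(e)\ge\gamma\theta$ and both ends at heights within $2\omega\theta$ of $\xi$. Return the largest value of $R(J,\xi)-F(e)-\gamma\theta$, or 0 if there is no such edge.
3. Split $J$ greedily from the left into maximal *pieces* $J_i$, each a single row or of span at most $\theta/m$ at height $\xi$. If $\sum_iR(J_i,\xi)>\tau(J,\xi)+\gamma\theta$, return 0.
4. Put $\theta_i=\tau(J_i,\xi)+\gamma\theta/(2m)$ and $\Theta=\sum_i\theta_i$. A *random piece* is $J_i$ with probability $\theta_i/\Theta$. Divide the window into $\gamma^{-12}$ equal *strips*.
5. Choose one random piece and probe every strip in it. Shortlist the $\gamma^{-6}$ strips with the largest answers.
6. Repeat $\gamma^{-3}$ times: choose a random piece $J_i$. In it, probe each shortlisted strip $\gamma^{-2}$ times, and probe $\gamma^{-8}$ independent uniformly random strips. Record the largest answer divided by $\theta_i$.
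7. Return $\Theta\cdot(\text{mean of the records})-4\gamma\theta$.

To *probe* a strip in $J_i$, first widen it by $2\beta\theta$ on each side. Cover it from the left with consecutive windows of length $2\omega\theta_i$. Call Scan$(J_i,\xi',\theta_i)$ for each of their centers $\xi'$, and take the largest answer. Every probe uses fresh randomness.

Two consecutive pieces have total span above $\theta/m$, so there are at most $2m$ pieces. Hence
$$\Theta\le(1+\gamma)\theta,\qquad|\xi'-\xi|\le3\omega\theta,\qquad\theta_i\le2\theta/m\ \text{ if }|J_i|>1.\tag{6}$$
By (5), $\tau(J_i,\xi')\le\tau(J_i,\xi)+6\gamma^{15}\theta\le\theta_i$. So the subcalls have valid arguments.

A *run* is the call Scan$((0,M],0,B)$, at depth 0, together with its descendants. A call at depth $k$ that reaches step 3 has $\theta_0<\theta\le4^{-k}B$, so $k<L$. Thus every call has depth at most $L$.

The search performs $\gamma^{-2}$ runs and subtracts the largest answer from $B$. It repeats this $O(h)$ times and returns the median.

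## 6 Correctness Analysis of the Strip Search

### 6.1 Savings are not overestimated

**Lemma 6.1.** *With probability at least $1-2^{-L}$, every call in a run returns at most $S(J,\xi)$.*

*Proof.* The answer 0 is always valid. In step 2, each queried edge gives $D(J,\xi)\le F(e)+4\omega\theta/\gamma\le F(e)+\gamma\theta$.

Consider a call that reaches step 7 and whose subcalls are valid. By (5) and (6), every probe in $J_i$ returns at most
$$s_i=\min\{\theta_i,\ S(J_i,\xi)+12\gamma^{15}\theta\}.$$
The test in step 3 and subadditivity give
$$\sum_iS(J_i,\xi)\le\tau(J,\xi)+\gamma\theta-D(J,\xi)\le S(J,\xi)+\gamma\theta.$$
Therefore $\sum_is_i\le S(J,\xi)+2\gamma\theta$.

The numbers $s_i$ are determined by the arguments of the call. By Hoeffding's inequality, the mean of $s_i/\theta_i$ over the pieces drawn in step 6 is at most $\sum_is_i/\Theta+\gamma$, except with probability $e^{-2/\gamma}$. In that case the answer is valid. A union bound over the $Mh^{O(1)}$ calls (Lemma 7.1) completes the proof. ∎

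### 6.2 Savings along a path are found

Fix a path $\pi=(e_1,\dots,e_M)$. Let $u_0$ be the source, $u_i$ the head of $e_i$, and $\ell_i$ the length of the move just before $e_i$. Put
$$\rho_i=\ell_i+V(e_i)-W(u_i)+W(u_{i-1})\ge0,\qquad d_i=\rho_i+2\ell_i+|z(e_i)-\sigma V(e_i)|.$$
Then $\sum_id_i\le\mathrm{dev}(\pi)$. From $u_{i-1}$ to $u_i$, the height changes by
$$\pm\ell_i+z(e_i)-\sigma(\ell_i+V(e_i)-\rho_i),$$
which is at most $d_i$ in absolute value. The height of the tail of $e_i$ is also within $d_i$ of that of $u_{i-1}$.

For an interval of rows $J$, define
$$d(J)=\sum_{i\in J}d_i,\qquad V(J)=\sum_{i\in J}(\ell_i+V(e_i)),\qquad g(J)=\sum_{i\in J}(V(e_i)-F(e_i)).$$
If $J=(i,i']$ and both $u_i$ and $u_{i'}$ have heights within $\Delta$ of $\xi$, then
$$V(J)\le\tau(J,\xi)+d(J)+2\Delta/\gamma,\qquad R(J,\xi)\le V(J)+2\Delta/\gamma.\tag{7}$$

A call on $J=(i,i']$ *tracks* $\pi$ if its window contains the height of $u_i$. The *target* of a call at depth $k$ is
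$$Z=g(J)-d(J)/\beta-\theta_0|J|-30\gamma(L+1-k)\theta.$$
For a call that tracks $\pi$, apply (7) with $\Delta=\omega\theta+d(J)$. Since $g(J)\le V(J)$, we obtain
$$Z\le(1-\gamma)\theta-\theta_0-d(J)/(2\beta).\tag{8}$$

**Lemma 6.2.** *For every $\alpha\ge0$, a call that tracks $\pi$ returns more than $\alpha$ with probability at least $(Z-\alpha)/\theta$.*

*Proof.* We use induction from the deepest calls upward, and may assume $\alpha<Z$. By (8), $\theta>\theta_0$ and $d(J)<2\beta\theta$. So (7) applies to $J$ and to its pieces with $\Delta=2\omega\theta$.

*One row.* The edge $e$ of $\pi$ in this row has $V(e)\ge g(J)>\gamma\theta$, and its ends have heights within $2\omega\theta$ of $\xi$. So it is queried. By (5) and (7), $R(J,\xi)\ge V(e)-d(J)-\gamma\theta$. The answer is thus at least $\min\{\theta,\,g(J)-d(J)-2\gamma\theta\}\ge Z$.

*Several rows.* The call passes the test in step 3, because (7) gives
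$$\sum_iR(J_i,\xi)\le\tau(J,\xi)+d(J)+2m\cdot8\gamma^{15}\theta\le\tau(J,\xi)+\gamma\theta.$$
All subcalls on $J_i$ have the same target $Z_i$. Put $Z'=\sum_iZ_i$. By (6) and $\gamma L\le1/2$, we have $Z'\ge Z+15\gamma\theta$.

Let the *home strip* be a strip containing the height of $\pi$ at the start of $J$. Since $d(J)<2\beta\theta$, every probe of the home strip includes a subcall that tracks $\pi$. So $Z_i\le\theta_i$ by (8), and induction gives
$$\Pr[\text{a probe of the home strip in }J_i\text{ exceeds }\alpha']\ge(Z_i-\alpha')/\theta_i\qquad(\alpha'\ge0).\tag{9}$$

Let $Y_i$ be the answer from probing a uniformly random strip in $J_i$. Choose a quantile $q_i\in[0,\theta_i]$ with
$$\Pr[Y_i>q_i]\le\gamma^7\le\Pr[Y_i\ge q_i],$$
and put $q=\sum_iq_i$. Let $\mathcal A$ be the event that the home strip is shortlisted.

Suppose step 5 chooses $J_i$. In expectation, at most $\gamma^{-5}$ strips answer more than $q_i$. By Markov's inequality, at most $\gamma^{-6}$ do so, except with probability $\gamma$. In that case all of them are shortlisted. Averaging (9) over the random piece gives
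$$\Pr[\mathcal A]\ge\sum_i\frac{\theta_i}{\Theta}\cdot\frac{Z_i-q_i}{\theta_i}-\gamma=\frac{Z'-q}{\Theta}-\gamma.\tag{10}$$

Now condition on the shortlist. The records in step 6 are independent, identically distributed, and lie in $[0,1]$. In $J_i$, some random strip answers at least $q_i$ with probability at least $1-e^{-1/\gamma}\ge1-\gamma$. On $\mathcal A$, by (9), some probe of the home strip answers at least $Z_i-\gamma\theta_i$ with probability at least $1-\gamma$.

So the expected record is at least $q/\Theta-\gamma$, and on $\mathcal A$ it is at least $Z'/\Theta-2\gamma$. By Hoeffding's inequality, with probability at least $1-\gamma$ the value in step 7 is:

- at least $q-8\gamma\theta$; and
- on $\mathcal A$, at least $Z'-8\gamma\theta\ge Z$.

If $\alpha<q-8\gamma\theta$, the answer exceeds $\alpha$ with probability at least $1-\gamma$. This is at least $Z/\theta$ by (8).

Otherwise $Z'-q\ge Z-\alpha+7\gamma\theta$. By (10) and (6), the answer exceeds $\alpha$ with probability at least
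$$\frac{Z-\alpha+7\gamma\theta}{(1+\gamma)\theta}-2\gamma\ \ge\ \frac{Z-\alpha}{\theta}.\qquad∎$$

**Accuracy in Theorem 4.1.** Take $\pi$ minimizing $F(\pi)+\mathrm{dev}(\pi)/\beta$. The initial call tracks $\pi$, and its target satisfies
$$Z\ge B-F(\pi)-\mathrm{dev}(\pi)/\beta-(30L+31)\gamma B.$$
By Lemma 6.2, a run returns at least $Z-\gamma B$ with probability at least $\gamma$. By Lemma 6.1, it returns at most $B-\mathrm{dist}_F(v)$ with probability at least $1-2^{-L}$. So the best of $\gamma^{-2}$ runs gives both required bounds with probability at least $9/10$. Taking the median reduces the failure probability to $n^{-10}$.

## 7 Runtime Complexity of the Strip Search

**Lemma 7.1.** *A run makes $Mh^{O(1)}$ calls.*

*Proof.* A call makes at most
$$\gamma^{-12}+\gamma^{-3}\big(\gamma^{-6}\gamma^{-2}+\gamma^{-8}\big)=(1+2\gamma)\gamma^{-12}$$
probes. A widened strip has length $2\gamma^{28}\theta(1+2\gamma^2)$. Since $\theta_i\ge\gamma^{14}\theta/2$, a probe makes $O(\gamma^{-2})$ subcalls.

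If $|J_i|>1$, each covering window has length at most $4\gamma^{29}\theta$ by (6). The covering windows then have total length at most $2\gamma^{28}\theta(1+3\gamma)$. So the third arguments of the subcalls in this probe sum to at most $(1+3\gamma)\gamma^{12}\theta$.

Over all probes, the third arguments of subcalls on more than one row therefore sum to at most $(1+6\gamma)\theta$. At any one depth, the third arguments of such calls sum to at most $(1+6\gamma)^LB\le2B$.

A call reaching step 3 has more than one row and has $\theta>\theta_0$. Hence there are at most $2LB/\theta_0=2LM/\gamma$ such calls. Each makes $\gamma^{-O(1)}$ subcalls, and no other call recurses. ∎

Only step 2 queries $F$. The ends of the queried edges lie in intervals of length $4\omega\theta/\gamma\le\gamma\theta$, and these edges have $U_0(e)\ge V(e)\ge\gamma\theta$. By Lemma 2.2(d), one call makes at most $(5A/\delta)^2$ queries. The whole search thus makes $MA^2h^{O(1)}\le MA^3$ queries.

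The remaining work consists of shortest-path computations on an explicit graph of size $M^{O(1)}$ and rational arithmetic. The arguments of a call arise from at most $L$ affine maps with $h^{O(1)}$-bit coefficients. Its answer is given by a formula of size $M^{O(1)}$ in such numbers. The total time is $M^{O(1)}$, which completes the proof of Theorem 4.1. ∎

## 8 Path Prediction: Proof of Theorem 4.2

We use optimistic regularized prediction [RS13], as does [Ope26]. The entropy is taken over edge probabilities as in [KWK10], with a correction term in the spirit of [SL14].

Put $\Delta_t(e)=P_{t-1}(e)-P_t(e)\in[0,V(e)/\lambda^2]$ and $\Delta_t(\mu)=\sum_e\mu_e\Delta_t(e)$. Edges with $V(e)=0$ contribute nothing to the sums over edges and are omitted. Define
$$\Psi_t(\mu)=\frac1\lambda\sum_eV(e)\mu_e\ln\mu_e+\sum_{j=1}^t\Big(P_j(\mu)+\frac{\Delta_j(\mu)}{\lambda}\Big).$$
Choose $\mu_t\in\mathcal K(v)$ minimizing $\Phi=\Psi_{t-1}+P_{t-1}$ to within $M^{-12}B$.

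To compute it, represent a distribution by the probabilities of edges and of consecutive pairs of edges. These are the unit flows in an explicit acyclic graph, and $\mathrm{dev}$ is linear in them. So $\mathcal K(v)$ is a rational polytope of size $M^{O(1)}$. The ellipsoid method [GLS88] tests emptiness and approximately minimizes the convex function $\Phi$ in time $M^{O(1)}$.

Let $\nu$ be an exact minimizer, and put $\mathrm{kl}(u,u')=u\ln(u/u')-u+u'$. First-order optimality gives, for all $\mu\in\mathcal K(v)$,
$$\Phi(\mu)\ge\Phi(\nu)+\frac1\lambda\sum_eV(e)\,\mathrm{kl}(\mu_e,\nu_e).\tag{11}$$
Here $\nu_e=0$ only if $\mu_e=0$ throughout $\mathcal K(v)$, because $u\ln u$ has slope $-\infty$ at 0.

Let $\chi_e=(\lambda-1)\Delta_t(e)/V(e)\in[0,1/\lambda]$. We have
$$\mu_e\chi_e\le\mathrm{kl}(\mu_e,\nu_e)+\nu_e(\exp(\chi_e)-1),\qquad\exp(\chi_e)-1\le\frac{\chi_e}{1-1/\lambda}.$$
Since $\Psi_t=\Phi-(1-1/\lambda)\Delta_t$, these bounds and (11) imply $\min\Psi_t\ge\Phi(\nu)-\Delta_t(\nu)$.

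Next we replace $\nu$ by $\mu_t$. On $[0,1]$ we have $\mathrm{kl}(u,u')\ge(u-u')^2/2$, and $V(e)\le MB$ by Lemma 2.2(c). So (11) gives $V(e)\,|(\mu_t)_e-\nu_e|\le\sqrt{2\lambda M^{-11}}\,B$ for each of the at most $M^4$ edges. Hence
$$\min\Psi_t\ge\Phi(\mu_t)-\Delta_t(\mu_t)-B/M\ge\min\Psi_{t-1}+P_t(\mu_t)-B/M.$$
Summing over $t$ gives
$$\sum_tP_t(\mu_t)\le\Psi_T(\pi)-\min\Psi_0+TB/M.$$

The entropy term vanishes at a single path, and the $\Delta_j$ telescope. So $\Psi_T(\pi)\le\sum_tP_t(\pi)+2B/\lambda$. Also $u\ln(1/u)\le u\ln M^5+M^{-5}$ and $\sum_eV(e)\le M^5B$, which give $-\min\Psi_0\le8LB/\lambda$. Since $\lambda=L^3$, the theorem follows. ∎

## 9 Total Deviation: Proof of Theorem 4.3

Each $V_j$ is sound by Lemma 2.2(a), and is at most $U$. So $V$ is $a$-approximate. Every path satisfies $V_j(\pi)\ge V_{j+1}(v)$. Averaging over $j<T$ gives $V(\pi)\ge V(v)-U(v)/T$, which proves (4).

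For a non-terminal node $v$ of the comparison tree, put
$$\varrho(v)=V(\pi_v)-V(v)+a\,\mathrm{ed}(v)/T.$$
By (4) and $B\le V(\pi_v)$, this is nonnegative and bounds both $V(\pi_v)-B$ and $B-V(v)$ from above. Telescoping and (1) give
$$\sum_v\varrho(v)\le2k_0+2aHk_0/T=O(aHk_0/T).$$

For any state, put $\psi(v)=z(v)^2/V(v)\le\mathrm{ed}(v)$, with $0/0=0$. Let $e_1,\dots,e_M$ be the edges of $\pi_v$. We use three facts: $|\sum_iz(e_i)-z(v)|\le\mathrm{mv}(\pi_v)$, $\sum_iV(e_i)\le B+\varrho(v)$, and $z(v)=\sigma B$. They give
$$\sum_i\frac{(z(e_i)-\sigma V(e_i))^2}{V(e_i)}\le\sum_i\psi(e_i)-\frac{z(v)^2}{B}+2\,\mathrm{mv}(\pi_v)+\varrho(v).$$
Since $|z(v)|\le\min\{B,V(v)\}$, we also have $z(v)^2/B\ge\psi(v)-\varrho(v)$.

Now sum over $v$. The $\psi$ terms telescope, so by (1) the left sides sum to $O(aHk_0/T)$. Moreover $\sum_v\sum_iV(e_i)\le2aHk_0$. The Cauchy–Schwarz inequality gives
$$\sum_v\sum_i|z(e_i)-\sigma V(e_i)|=O(aHk_0/\sqrt T).$$
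The other terms of $\mathrm{dev}(\pi_v)$ are at most $\varrho(v)+2\,\mathrm{mv}(\pi_v)$, and these sum to $O(aHk_0/T)$. ∎

## 10 Recovering the Edits: Proof of Corollary 1.2

We reduce alignment to estimation by recursive splitting, an idea from [CGKK18]. Let $K=2^{\lceil h^{1-c/4}\rceil}$. For a pair $(x',y')$ with $|x'|\le K^2$, use exact dynamic programming.

Otherwise, estimate $\mathrm{ed}(x',y')$ by Theorem 1.1, obtaining $k$, and stop if $k=0$. Cut $x'$ into $K$ nearly equal parts. As candidates for each internal cut of $y'$, take the multiples of $\max\{1,\lfloor k/(Kh)\rfloor\}$ within distance $2k$ of the corresponding cut of $x'$. There are $O(Kh)$ candidates per cut. Rounding the optimal cuts down to candidates preserves their order and adds at most $2k/h$ to the total distance.

Estimate the distance from each part of $x'$ to each candidate interval. Every estimate is the median of $O(h)$ runs. The parts have length at least $K$, so the relative error is at most $h^{-3c/4}$. By dynamic programming, choose nondecreasing cuts minimizing the sum of the estimates. Then recurse on the $K$ resulting pairs.

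The recursion has depth $O(h^{c/4})$, and each level loses a factor $1+O(h^{-3c/4})$. The final factor is $1+O(h^{-c/2})$. The pairs at one level are disjoint, so the total time is $n\,K^{O(1)}2^{h^{1-c}}$. Both bounds are within those claimed. ∎
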